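\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{hypA}{Hypothesis (A)}
\newtheorem*{hypB}{Hypothesis (B)}
\newtheorem*{hypC}{Hypothesis (C)}
\newtheorem*{hypE}{Hypothesis (E)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\M}{\overline{M}}
\newcommand{\g}{\bar g}
\newcommand{\bnabla}{\overline{\nabla}}
\newcommand{\Ric}{\overline{\operatorname{Ric}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\second}{\operatorname{II}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

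\title[Maximal hypersurfaces in asymptotically flat spacetimes]{Maximal hypersurfaces in asymptotically flat spacetimes: existence without a uniform interior condition}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the existence of maximal Cauchy hypersurfaces in asymptotically flat, globally hyperbolic spacetimes of dimension at least $4$ that satisfy the strong energy condition. Asymptotic flatness is required only near spatial infinity, and no uniformity is assumed in the interior. It is enough that one large ball of a Cauchy hypersurface have precompact Cauchy development, or admit barriers. The required radius depends only on the asymptotic constants. In particular, if the spacetime is null geodesically complete, it has exactly one maximal slice for each asymptotic time. The barrier condition for all balls is necessary and sufficient for the maximal foliation to exist for all times. If the metric tends to the flat one at large distances, uniformly in time, this foliation covers the domain of outer communications. The proof rests on a differential inequality for the boundary angle of solutions to the Plateau problem.
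\end{abstract}

\subjclass[2020]{Primary 53C42, 53C50; Secondary 35J93, 83C05, 83C75}
\keywords{Maximal hypersurface, Lorentzian mean curvature, asymptotically flat spacetime, maximal foliation}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the existence of entire spacelike hypersurfaces
\[
\Sigma^m\subseteq\M^{m+1},\qquad m\ge 3,
\]
with zero mean curvature in an asymptotically flat spacetime $(\M,\g)$. These \emph{maximal} hypersurfaces take the place of the spacelike hyperplanes, which are the only entire examples in Minkowski space \cite{CY}. They were the setting of the first proof of the positive mass theorem \cite{SY}, and they provide the time function in the stability theorem of Christodoulou \& Klainerman \cite{CK}. Eardley \& Smarr \cite{ES} and Marsden \& Tipler \cite{MT} advocated them as the natural slicing of an isolated system. In that picture, maximal slices should exist for all times, keep away from singularities, and sweep out the region outside the black holes.

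For compact hypersurfaces there is a general theory. After the work of Bartnik \& Simon \cite{BS} and Gerhardt \cite{Ge}, Bartnik \cite{Ba84,Ba88} solved the Plateau problem
\begin{equation}\label{plateau}
H_\Sigma=0,\qquad \partial\Sigma=\partial B,
\end{equation}
for any compact acausal spacelike hypersurface $B$ of a globally hyperbolic spacetime whose Cauchy development $D(B)$ satisfies the following condition.

\begin{hypC}
$D(B)$ has compact closure in $\M$.
\end{hypC}

The same hypothesis underlies the recent work of Maniscalco \& Mari \cite{MM}, where the mean curvature of a surface is prescribed as a measure. See also De Filippis \& Mingione \cite{DM} for unbounded mean curvature in Minkowski space. Here we keep the mean curvature equal to zero, and ask what (C) yields when the boundary is sent to infinity.

Much less is known about entire solutions.
\begin{itemize}
\item Maximal slices persist under small perturbations of the metric \cite{CFMOY}.
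\item Bartnik \cite{Ba84} obtained them under hypotheses that are uniform in time. The metric and its derivatives decay in an exterior chart defined for all $t\in\R$, and the interior satisfies a uniformity condition.
\item Bartnik, Chru\'sciel \& \'O Murchadha \cite{BCO} weakened the decay assumptions and treated strictly stationary spacetimes. For general vacuum developments they found slices that are maximal \emph{outside a compact set}.
\item Stationary spacetimes with black holes were studied by Chru\'sciel \& Wald \cite{CW}, and boosted hypersurfaces in Schwarzschild spacetime by Cogo \cite{Co}.
\item Some assumption on the interior is needed: Brill \cite{Br} and Witt \cite{Wi} gave asymptotically flat solutions of the Einstein equations with no maximal slice.
\end{itemize}
Hypotheses that are uniform in time are hard to verify for a dynamical spacetime. As far as we know, it has been open whether a maximal slice exists even when the spacetime is vacuum and geodesically complete.

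The difficulty can be seen in Born's solution \cite{Bo},
\begin{equation}\label{born}
t=\int_{|x|}^\infty\frac{Q\,d\sigma}{\sqrt{\sigma^{2m-2}+Q^2}},
\end{equation}
a graph in Minkowski space whose mean curvature is a Dirac measure of mass proportional to $Q$. Seen from far away, the interior of $\M$ acts on a solution of \eqref{plateau} like a point charge, and the exterior geometry does not bound $Q$. If $Q$ diverges as $\partial B$ recedes, the solutions escape to infinity along a light cone. We show that the strong energy condition prevents this, whatever the interior looks like.

Our asymptotic assumption involves only a wedge around spatial infinity. We write $\eta$ for the Minkowski metric, and $r=|x|$.

\begin{hypA}
There are a smooth spacelike Cauchy hypersurface $S$, constants $\theta,\alpha\in(0,1)$ and $R_0>0$, and an open set $U\subseteq\M$ with coordinates
\[
U=\{(t,x)\in\R\times\R^m \ :\ r>R_0,\ |t|<\theta r\},
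\]
such that $S\cap U=\{t=0\}$, the \emph{balls} $B_R\doteq S\setminus\{r>R\}$, $R>R_0$, are compact domains exhausting $S$, and
\[
|\partial^j(\g-\eta)|\le c_j R_0^\alpha\, r^{-\alpha-j}\qquad\text{on $U$, for each } j\ge0 .
\]
The coordinate $t$ increases towards the future for large $r$.
\end{hypA}

\begin{hypE}
$\Ric(Y,Y)\ge0$ for every timelike vector $Y$.
\end{hypE}

Both hold for the development of smooth asymptotically flat vacuum data; see Appendix \ref{app_einstein}. We call $m,\theta,\alpha,c_0,\dots,c_3$ the \emph{asymptotic constants}.

A \emph{maximal slice} is a smooth spacelike Cauchy hypersurface with $H=0$ that, outside a compact set, is a graph $\{t=u(x)\}\subseteq U$ with $u=o(r)$. In Proposition \ref{prop_asy} we fix a maximal graph $t=v(x)$, defined only for large $r$, and show that every maximal slice has an \emph{asymptotic time}
\[
s=\lim_{r\to\infty}(u-v)\in\R .
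\]

To allow for black holes we use a weaker form of (C). Mean curvatures are taken with respect to the future normal, so a contracting hypersurface has $H<0$.

\begin{hypB}
The ball $B_R$ \emph{admits barriers}: there are smooth spacelike Cauchy hypersurfaces $S^-$ and $S^+\subseteq I^+(S^-)$ such that the set
\[
W_R\doteq\{2R_0\le r\le R,\ |t|\le\theta r/2\}\subseteq U
\]
lies strictly between them, and
\[
H_{S^+}<0\ \text{ on } S^+\cap\overline{D(B_R)},\qquad H_{S^-}>0\ \text{ on } S^-\cap\overline{D(B_R)} .
\]
\end{hypB}

\begin{remark}
If $B_R$ satisfies (C) then it satisfies (B), since $S^\pm$ can be chosen disjoint from $\overline{D(B_R)}$. In general the signs are prescribed only on compact sets. They are the signs one has near a crushing singularity in the sense of \cite{ES}. The model is a hypersurface of small constant area radius inside a Schwarzschild black hole.
\end{remark}

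We can now state the main result.

\begin{theorem}\label{main}
Let $\M$ be a globally hyperbolic spacetime of dimension $m+1\ge4$ satisfying \textup{(A)} and \textup{(E)}. There is a constant $\Lambda$, depending only on the asymptotic constants, with the following property. Assume that $B_R$ satisfies \textup{(C)}, or more generally \textup{(B)}, for one radius $R>\Lambda R_0$, and let
\[
I\doteq\{s\in\R\ :\ \Lambda(R_0+|s|)<R\}.
\]
Then:
\begin{itemize}
\item[(i)] for each $s\in I$ there is exactly one maximal slice $\Sigma_s$ with asymptotic time $s$, and it is complete;
\item[(ii)] setting $\ell=R_0+|s|$, the slice $\Sigma_s$ contains a graph $t=u_s(x)$ over $\{r\ge\Lambda\ell\}$, with
\[
|u_s-v-s|\le\Lambda\,\ell\,(\ell/r)^{\alpha};
\]
\item[(iii)] the slices $\Sigma_s$, $s\in I$, form a smooth foliation of an open subset of $\M$. Its lapse takes values in $(0,1]$ and tends to $1$ at infinity on each leaf.
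\end{itemize}
\end{theorem}

The constant $\Lambda$ does not depend on the curvature, the topology or the light crossing time of the interior. Letting $R\to\infty$, we obtain a characterization of the spacetimes in which the maximal slicing exists for all times.

\begin{theorem}\label{global}
Let $\M$ be a globally hyperbolic spacetime of dimension $m+1\ge4$ satisfying \textup{(A)} and \textup{(E)}. The following are equivalent:
\begin{itemize}
\item[(a)] for each $s\in\R$ there is a maximal slice with asymptotic time $s$;
\item[(b)] after decreasing $\theta$ and increasing $R_0$ if necessary, every large ball $B_R$ satisfies \textup{(B)}.
\end{itemize}
When they hold, the maximal slices of $\M$ are exactly the leaves of a smooth foliation $\{\Sigma_s\}_{s\in\R}$ of an open set $\Omega\subseteq\M$. They do hold if $\M$ is null geodesically complete.
\end{theorem}

One cannot expect $\Omega=\M$ in general, because maximal slices stop at a limit hypersurface inside a Schwarzschild black hole \cite{ES}. To speak of the outside of the black holes we need an exterior region for all times. There we assume only $C^0$ decay, which is compatible with gravitational radiation.

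\begin{theorem}\label{cover}
Assume that the conditions of Theorem \ref{global} hold. Suppose that the coordinates in \textup{(A)} extend to an open set $\R\times\{r>R_0\}\subseteq\M$ on which $\sup_t|\g-\eta|\to0$ as $r\to\infty$, and set $\E_R\doteq\R\times\{r\ge R\}$. Then, for large $R$, the foliated region $\Omega$ contains the domain of outer communications $I^-(\E_R)\cap I^+(\E_R)$. In particular, if there are no black or white holes, all of $\M$ is foliated by maximal Cauchy hypersurfaces.
\end{theorem}

\begin{remark}
The linear dependence of $I$ on $R$ in Theorem \ref{main} is optimal. Remove from Minkowski space the causal future of the point $(R+1,0)$. Then $B_R$ satisfies (C), but by \cite{CY} there is no maximal slice asymptotic to $t=s$ when $s\ge R+1$.
\end{remark}

\begin{remark}
Bartnik's theorem in \cite{Ba84} requires no energy condition, so it is not contained in ours. We also make no claim that the singularities of general solutions to the Einstein equations satisfy (B).
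\end{remark}

The proof of Theorem \ref{main} is outlined in Section \ref{sec_outline}. It uses Bartnik's solution of \eqref{plateau} and his gradient estimates, the comparison argument of Brill \& Flaherty \cite{BF}, and exterior maximal graphs as in \cite{BCO}. The new ingredient is the height estimate. We move the boundary outwards and follow the angle between the solution and a reference hypersurface. The interior enters the evolution of this angle only through the normal derivative of a Jacobi field, and under (E) this term has a sign at the relevant point. The resulting inequality forces the angle to decay at an integrable rate, with constants independent of its initial value.

The sign just mentioned needs the full strength of (E), whereas null completeness already gives (C) under the null energy condition. This suggests the following problem.

\begin{question}
Does a null geodesically complete, globally hyperbolic spacetime satisfying \textup{(A)} and the null energy condition always contain a maximal slice?
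\end{question}

\section{Preliminaries}

\subsection*{Globally hyperbolic spacetimes}
Spacetimes are smooth and connected, and we follow \cite{HE,ON} for causality. We write $y\le y'$ if $y'\in J^+(y)$, and $y\ll y'$ if $y'\in I^+(y)$. The development $D(B)$ of an achronal set consists of the points $y$ such that every inextendible causal curve through $y$ meets $B$. We use two results of Bernal \& S\'anchez \cite{BeSa}, valid in any globally hyperbolic spacetime.
\begin{itemize}
\item[(S1)] Every compact acausal spacelike hypersurface with boundary is contained in a smooth spacelike Cauchy hypersurface.
\item[(S2)] Every smooth spacelike Cauchy hypersurface $S'$ is the level set $\{\tau=0\}$ of a splitting $\M=\R\times S'$, $\g=-\Phi^2d\tau^2+h_\tau$, whose level sets are spacelike Cauchy hypersurfaces.
\end{itemize}

\begin{notation}
From now on (A) and (E) are in force. We rescale the metric and the coordinates so that $R_0=1$. Unless stated otherwise, constants $C,C_1,\dots$ and those implicit in $O(\cdot)$ depend only on the asymptotic constants. The symbols $D$ and $\Delta$ refer to the Euclidean coordinates $x$.
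\end{notation}

\subsection*{Spacelike graphs}
Fix $r_0\ge2$ such that $\g-\eta$ has operator norm at most $1/10$ on
\[
W\doteq\{r\ge r_0,\ |t|\le\theta r/2\}.
\]
In $W$, causal curves satisfy $|dx|\le2|dt|$, curves with $|dx|\le|dt|/2$ are timelike, and graphs with $|Du|\le1/2$ are spacelike.

The set $W$ is closed in $\M$. Indeed, $(t,x)\in W$ is causally related to $(0,x)$, and $J^\pm(Z)\cap S$ is compact for compact $Z$. We can therefore choose a smooth future timelike vector field $T$ on $\M$ with $T=\partial_t$ on $W$. Let $\pi:\M\to S$ be the projection along its integral curves. We extend $t$ from $W$ to $\M$ as the flow time from $S$, and we write $r$ for $r\circ\pi$. Then $(t,\pi)$ identifies $\M$ with an open subset of $\R\times S$ whose fibres are intervals. Every smooth spacelike Cauchy hypersurface is a graph $t=u(x)$ over $S$. The region between two continuous graphs over a compact set is compact.

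A \emph{cap} over $B_\rho$ is a graph over $B_\rho$, smooth and spacelike up to the boundary, whose boundary values extend to a smooth spacelike graph over $\{r\ge\rho\}$. We often identify a graph with its function. By the next lemma, caps are acausal.

\begin{lemma}\label{lem_graphs}
\begin{itemize}
\item[(i)] A continuous graph $u$ over $S$ that is smooth and spacelike over $B_\rho$ and over $\{r\ge\rho\}$ is acausal. If $u=o(r)$, it is a Cauchy hypersurface.
\item[(ii)] If $\Sigma$ is an acausal graph over $B_\rho$, $\rho\ge2r_0$, and $|t|\le\theta\rho/10$ on $\partial\Sigma$, then $D(\Sigma)\subseteq D(B_{2\rho})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Both pieces are spacelike. Hence, along a future causal curve, $t-u\circ\pi$ passes from negative to positive values at each of its zeros. So it has at most one zero.

Let $u=o(r)$, and suppose that an inextendible causal curve misses the graph, say by staying below it. After crossing $S$ it remains in $\{0\le t\le u\}$. By strong causality it eventually stays outside any given compact set, so $r\to\infty$ and the curve eventually lies in $W$. There $r\le \mathrm{const}+2t\le\mathrm{const}+o(r)$, a contradiction.

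(ii) Suppose that a causal curve joins a point $z\in S$ with $r(z)>2\rho$ to a point $y\in\Sigma$, say with $z\le y$. The curve contains a point $y'$ with $r(y')=\rho$ and $t(y')\ge0$. If $t(y')\le\theta\rho/10$, then followed backwards from $y'$ it stays in $W$ and meets $S$ where $r\le6\rho/5$, which is false. So $t(y')>\theta\rho/10$, and $y'\in I^+(\partial\Sigma)$. Since $y'\le y$, this contradicts acausality. Thus every inextendible causal curve that meets $\Sigma$ meets $B_{2\rho}$.
\end{proof}

\subsection*{Mean curvature}
For a spacelike hypersurface $\Sigma$ with future unit normal $N$, set $\second(Y,Z)=\g(\bnabla_YN,Z)$ and $H=\operatorname{tr}\second$. We write
\[
\omega\doteq-\g(T,N),\qquad w\doteq\frac{\omega}{\sqrt{-\g(T,T)}}\ge1,
\]
and call $w$ the \emph{tilt function}. Note that $\omega\ge1/2$ in $W$.

The mean curvature $H(u)$ of a spacelike graph is a quasilinear elliptic operator. In $W$ it has the form
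\begin{equation}\label{eq_H}
H(u)=a^{ij}(\g,Du)\,u_{ij}+b(\g,\partial\g,Du),
\end{equation}
with $\g$ and $\partial\g$ evaluated at $(u(x),x)$. The coefficients are smooth, $b$ is linear in $\partial\g$, and $a^{ij}-\delta^{ij}=O(|\g-\eta|+|Du|^2)$ when $|Du|\le1/2$.

For graphs lying in a fixed compact set, a bound on $w$ makes the equation $H(u)=0$ uniformly elliptic. It then gives bounds on all derivatives of $u$, both in the interior and up to smooth boundary data \cite[Theorems 13.6, 13.7 and Chapter 6]{GT}.

At a maximal graph $\Sigma$, the linearization of $H$ is $\varphi\mapsto\J(\omega\varphi)$, where
\begin{equation}\label{eq_J}
\J f=\Delta_\Sigma f-Vf,\qquad V\doteq|\second|^2+\Ric(N,N)\ge0 .
\end{equation}
Thus $\J$ obeys the maximum principle, and its Dirichlet problem on a cap is uniquely solvable. The following comparison principle is essentially due to Brill \& Flaherty \cite{BF}.

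\begin{lemma}\label{lem_comp}
If $u_1,u_2$ are maximal caps over $B_\rho$ and $u_1\le u_2$ on $\partial B_\rho$, then $u_1\le u_2$.
\end{lemma}

\begin{proof}
On the graph of $u_2$, solve $\J(\omega\varphi)=-1$ with $\varphi=0$ on the boundary. For small $\eps>0$, the graph $\Sigma_2$ of $u_2+\eps\varphi$ is a cap with $H<0$. Let $\Sigma_1$ be the graph of $u_1$.

Suppose that $u_1>u_2+\eps\varphi$ somewhere. Then the Lorentzian distance from $\Sigma_2$ to $\Sigma_1$ is positive, and it is attained by a timelike geodesic $\gamma$ from $y_2\in\Sigma_2$ to $y_1\in\Sigma_1$. If $y_2\in\partial\Sigma_2$, the point of $\partial\Sigma_1$ with the same projection lies in $I^-(y_1)$, against the acausality of $\Sigma_1$. In the same way $y_1\notin\partial\Sigma_1$. So $\gamma$ is orthogonal to both caps. Summing the second variation of length over a parallel orthonormal normal frame, we get
\[
H_{\Sigma_1}(y_1)-H_{\Sigma_2}(y_2)+\int_\gamma\Ric(\gamma',\gamma')\le0 .
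\]
This is impossible. Hence $u_1\le u_2+\eps\varphi$, and we let $\eps\to0$.
\end{proof}

We need the following two results of Bartnik.

\begin{prop}[{\cite[Section 4]{Ba84}; see also \cite[Section 6, Step 1]{MM}}]\label{prop_bartnik}
Let $B$ be a smooth compact acausal spacelike hypersurface with boundary in a globally hyperbolic spacetime, satisfying \textup{(C)}. Then \eqref{plateau} has a compact achronal solution $\Sigma$, smooth and spacelike up to the boundary, with $D(\Sigma)=D(B)$.
\end{prop}

\begin{prop}[{\cite[Section 3]{Ba84}, \cite[Section 3]{Ba88}}]\label{prop_tilt}
Let $Z$ be compact, and let $\tau$ be a smooth function with timelike gradient near $Z$. There are constants $C$ and $\lambda$ such that, on every compact maximal hypersurface $\Sigma\subseteq Z$ with boundary:
\begin{itemize}
\item[(i)] $\sup_\Sigma w\le C\sup_{\partial\Sigma}w$;
\item[(ii)] $w\,\tau_+^\lambda\le C$, provided that $\tau\le0$ on $\partial\Sigma$.
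\end{itemize}
The constants depend only on $m$, on $C^2$ bounds over $Z$ for $\g,\g^{-1},T,\tau$, and on positive lower bounds for $-\g(T,T)$ and $-\g(\bnabla\tau,\bnabla\tau)$.
\end{prop}

\begin{proof}
We recall the argument in order to exhibit the dependence of the constants. The Jacobi equation \cite[Proposition 2.1]{Ba84} and the definition of $w$ give
\[
\Delta_\Sigma w\ge w|\second|^2-C(w^2|\second|+w^3),\qquad |\nabla w|\le w\|\second\|_{\rm op}+Cw^2 .
\]
Since $H=0$, we have $|\second|^2\ge\frac m{m-1}\|\second\|^2_{\rm op}$. Therefore
\[
\Delta_\Sigma\log w\ge\tfrac1m|\nabla\log w|^2-Cw^2 .
\]
Moreover $|\Delta_\Sigma\tau|\le Cw^2$ and $|\nabla\tau|^2\ge w^2/C-C$. At an interior positive maximum of $we^{\lambda\tau}$, or of $w\tau_+^\lambda$, with $\lambda>m$, these inequalities yield
\[
(\lambda^2/m-\lambda)(w^2/C-C)\le C(1+\lambda)w^2 .
\]
For large $\lambda$ this bounds $w$ at that point, and both claims follow.
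\end{proof}

\section{Consequences of hypotheses (A) and (B)}

\subsection{Maximal graphs in the wedge}

\begin{lemma}\label{lem_ext}
Let $\rho\ge4r_0$, and let $u$ be a maximal graph over $\{\rho/4\le r\le4\rho\}$ with $|u|\le\theta r/50$. Then on $\{r=\rho\}$ we have $w\le C$ and $|D^ju|\le C_j\rho^{1-j}$, with constants independent of $u$ and $\rho$.
\end{lemma}

\begin{proof}
Let $\sigma=|x_0|\in[\rho/2,2\rho]$. On the subset $\{|x-x_0|\le\sigma/2,\ |t|\le\theta\sigma/4\}$ of $W$, consider
\[
\tau=\frac t\sigma+\frac\theta{25}-\frac{2\theta}5\,\frac{|x-x_0|^2}{\sigma^2}.
\]
Its level sets have slope at most $2/5$. On the graph of $u$ we have $\tau\ge\theta/50$ over $x_0$, and $\tau<0$ over $\{|x-x_0|=\sigma/2\}$. After rescaling by $\sigma^{-1}$, Proposition \ref{prop_tilt}(ii) applies with uniform constants and gives $w(x_0)\le C$. Interior elliptic estimates give the remaining bounds.
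\end{proof}

The next proposition is a perturbative statement about the end, of the kind obtained in \cite{BCO}. Its proof is in Appendix \ref{app_asy}.

\begin{prop}\label{prop_asy}
\begin{itemize}
\item[(i)] There is a maximal graph $v$ over $\{r\ge C\}$ such that $|D^jv|\le C_jr^{1-\alpha-j}$ for each $j$. For $j\le2$, the constant $C_j$ depends only on the asymptotic constants.
\item[(ii)] If $u=o(r)$ is a maximal graph defined for large $r$, there is $s\in\R$ such that $D^j(u-v-s)=O(r^{-\alpha-j})$ for each $j\ge0$, with constants depending on $u$ and $j$.
\end{itemize}
\end{prop}

We fix $v$ once and for all. Suppose that the graph of $v+\varphi$ lies in $W$ and that $|D\varphi|\le1/4$. Then \eqref{eq_H} gives, for $r\ge C$,
\begin{equation}\label{eq_pert}
H(v+\varphi)=\Delta\varphi+O\Big((r^{-\alpha}+|D\varphi|^2)|D^2\varphi|+r^{-1-\alpha}|D\varphi|+r^{-2-\alpha}|\varphi|\Big).
\end{equation}

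\subsection{The Plateau problem between barriers}

\begin{lemma}\label{lem_start}
Assume that $B_R$ satisfies \textup{(B)}, and let $2r_0\le\rho\le R/2$. Let $S'$ be a smooth spacelike Cauchy hypersurface with $|t|\le\theta\rho/10$ on $\Gamma\doteq S'\cap\{r=\rho\}$. Then $\Gamma$ bounds a maximal cap lying strictly between $S^-$ and $S^+$.
\end{lemma}

\begin{proof}
The region $I^+(S^-)\cap I^-(S^+)$ is globally hyperbolic and contains $\Gamma$, and its Cauchy hypersurfaces are Cauchy in $\M$. Apply (S1) in this region to a thin collar of $\Gamma$ in $S'$. We obtain a cap $\Sigma$ with boundary $\Gamma$ that lies strictly between $S^\pm$. By Lemma \ref{lem_graphs}, $D(\Sigma)\subseteq D(B_R)$. We now widen the light cones beyond the barriers so that $\Sigma$ satisfies (C).

By (S2), write $\M=\R\times S^+$ and $\g=-\Phi^2d\tau^2+h_\tau$, with $S^+=\{\tau=0\}$. Let $A\subseteq S^+$ be the projection of $\Sigma$ in this splitting, so that $\overline{D(\Sigma)}\subseteq\R\times A$. Let $A'$ be a compact connected domain containing $A$ in its interior. By compactness there is $\eps>0$ such that the level sets of $\tau$ have $H<0$ on $\overline{D(\Sigma)}\cap\{0\le\tau\le\eps\}$.

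Increase $\Phi$ on a compact subset of $\{0<\tau<\eps\}$. Make it so large on $[\eps/3,2\eps/3]\times A'$ that each point of $\{2\eps/3\}\times A$ is joined to $\{\eps/3\}\times(A'\setminus A)$ by a timelike curve. This does not change the sign of the mean curvature of the level sets. Make the time-reversed change in the past of $S^-$, and call the resulting metric $\g'$.

The hypersurfaces $S^\pm$ are still Cauchy for $\g'$, and $\Sigma$ is still acausal. Since the cones have become wider, the development $D'(\Sigma)$ for $\g'$ is contained in $D(\Sigma)$. From a point of $[\eps,\infty)\times A$, a past timelike curve can leave $\R\times A$ while $\tau>0$, and then continue vertically without meeting $\Sigma$. Hence $D'(\Sigma)\subseteq\{\tau<\eps\}$. Together with the analogous bound in the past, this shows that $D'(\Sigma)$ is precompact.

Proposition \ref{prop_bartnik} gives a $\g'$-maximal hypersurface $\Sigma'$ with boundary $\Gamma$ and $D'(\Sigma')=D'(\Sigma)$. The field $T$ is timelike for $\g'$, so $\Sigma'$ is a graph over $B_\rho$. If $\max_{\Sigma'}\tau\ge0$, then $\Sigma'$ touches from the past, at an interior point, a level set of $\tau$ with negative mean curvature. This is impossible. So $\Sigma'$ lies strictly below $S^+$, and likewise strictly above $S^-$. In that region $\g'=\g$.
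\end{proof}

\subsection{Completeness implies (C)}
Let $\nu$ be the future unit normal of $S$, and $e$ the outer unit normal of $\partial B_R$ in $S$. The next lemma is an instance of Penrose's focusing argument \cite{Pe}.

\begin{lemma}\label{lem_complete}
Let $R\ge C$. If all the null geodesics leaving $\partial B_R$ with velocity $\pm\nu-e$ are defined on $[0,2R]$, then $B_R$ satisfies \textup{(C)}.
\end{lemma}

\begin{proof}
By (A), both families have initial expansion less than $-(m-1)/(2R)$. By (E) and continuity, $\Ric\ge0$ on null vectors. So each of these geodesics has a focal point in $(0,2R)$.

Let $E=\{r\ge R\}\subseteq S$. The set $J^+(E)$ is closed, and $\mathcal N=\partial J^+(E)$ is a closed achronal topological hypersurface. Each point of $\mathcal N\setminus E$ lies on a geodesic of the future family, not beyond its first focal point. So $\mathcal N$ is the union of $E$ and a compact set, and $\pi(\mathcal N)$ is closed in $S$. It is also open, by invariance of domain. Hence $\mathcal N$ is a continuous graph over $S$.

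The set $D^+(B_R)$ does not meet $I^+(E)$. It therefore lies in the compact region between $S$ and $\mathcal N$ over $B_R$. The same argument applies to $D^-(B_R)$.
\end{proof}

\section{Outline of the proof of Theorem \ref{main}}\label{sec_outline}

Fix $s\in\R$. Set
\[
\ell\doteq1+|s|,\qquad \rho_1\doteq C_1\ell,
\]
where $C_1$ is large, and will be increased once more in Section \ref{sec_estimates}. Let $\chi$ be a fixed cutoff function with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. We choose $C_1\ge8r_0$ so that $|v+s|\le\theta r/100$ for $r\ge\rho_1/2$, and so that $\chi(r/\rho_1)(v+s)$ has slope at most $1/2$. By Lemma \ref{lem_graphs}, the graph of the latter function is a smooth spacelike Cauchy hypersurface. It contains
\[
P\doteq\{t=v(x)+s,\ r\ge\rho_1\},\qquad \Gamma_\rho\doteq P\cap\{r=\rho\}.
\]
For $\rho\ge\rho_1$ we look for a cap solving
\begin{equation}\label{Prho}\tag{$\mathrm P_\rho$}
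H(u^\rho)=0\ \text{ in } B_\rho,\qquad u^\rho=v+s\ \text{ on }\partial B_\rho .
\end{equation}

\smallskip
\noindent\textbf{Step 1.} \emph{Approximating solutions.} Problem \eqref{Prho} is solvable for $\rho=\rho_1$. The solution continues to a smooth family on a maximal interval $[\rho_1,\rho_\infty)$.

\smallskip
\noindent\textbf{Step 2.} \emph{Confinement.} The normal speed of the family is at most $C(\ell/\rho)^{1+\alpha}$ (Proposition \ref{prop_decay}). This is integrable in $\rho$, so the caps stay close to $P$ outside a fixed ball. Inside that ball they are held by the barriers.

\smallskip
\noindent\textbf{Step 3.} \emph{Continuation.} The bound on the speed also controls the tilt at the boundary. It follows that $\rho_\infty=\infty$, although larger balls need not satisfy (B).

\smallskip
\noindent\textbf{Step 4.} \emph{Existence of a limit.} Along a sequence $\rho\to\infty$, the caps converge smoothly to a maximal slice with asymptotic time $s$.

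\smallskip
\noindent\textbf{Step 5.} \emph{Uniqueness and foliation.} These follow from the implicit function theorem and Lemma \ref{lem_comp}.

\section{Main estimates}\label{sec_estimates}

In this section $u^\rho$, $\rho\in[\rho_1,\rho_\infty)$, is a smooth family of caps solving \eqref{Prho}, with graphs $\Sigma^\rho$. Hypothesis (B) is not used. The normal speed
\[
f\doteq\omega\,\partial_\rho u^\rho
\]
satisfies $\J f=0$ on $\Sigma^\rho$.

\subsection{Evolution of the boundary angle}
Let $\nu$ now be the future unit normal of $P$, and $e$ the outer unit normal of $\Gamma_\rho$ in $P$. The spheres $\Gamma_\rho$ are carried into one another by the flow of
\[
X=\psi e,\qquad \psi\doteq1/e(r).
\]
We set
\[
k_e\doteq\diver_{\Gamma_\rho}e,\qquad k_\nu\doteq\diver_{\Gamma_\rho}\nu .
\]
The outer unit conormal $n$ of $\Sigma^\rho$ and the vector $e$ are both normal to $\Gamma_\rho$. They point to the same side of the timelike hypersurface $\{r=\rho\}$. Hence there is a smooth function $\beta$, the \emph{boundary angle}, such that along $\Gamma_\rho$
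\begin{equation}\label{eq_angle}
N=\cosh\beta\,\nu-\sinh\beta\,e,\qquad n=\cosh\beta\,e-\sinh\beta\,\nu .
\end{equation}

\begin{lemma}\label{lem_angle}
Along $\Gamma_\rho$ we have $f=\psi\sinh\beta$, and
\begin{equation}\label{eq_riccati}
X(\beta)=-\partial_nf-\psi\sinh\beta\,\big(k_e\cosh\beta-k_\nu\sinh\beta\big)+\psi H_P .
\end{equation}
\end{lemma}

\begin{proof}
Parametrize the caps so that boundary points move with velocity $X$. By \eqref{eq_angle},
\[
X=\psi\sinh\beta\,N+\psi\cosh\beta\,n .
\]
The normal speed does not depend on the parametrization, so $f=\psi\sinh\beta$.

Under a variation with velocity $fN+Y$, where $Y$ is tangent, the covariant derivative of $N$ is $\nabla f+\bnabla_YN$. Thus
\[
\g(\bnabla_XN,n)=\partial_nf+\psi\cosh\beta\,\second(n,n).
\]
On the other hand, differentiate \eqref{eq_angle} and use $\g(\bnabla_Xe,\nu)=-\g(\bnabla_X\nu,e)$. This gives
\[
\g(\bnabla_XN,n)=-X(\beta)+\g(\bnabla_X\nu,e)=-X(\beta)+\psi(H_P-k_\nu).
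\]
Finally, $\Sigma^\rho$ is maximal, so
\[
\second(n,n)=-\diver_{\Gamma_\rho}N=k_e\sinh\beta-k_\nu\cosh\beta .
\]
Combining the last three identities with $\cosh^2\beta-1=\sinh^2\beta$, we obtain \eqref{eq_riccati}.
\end{proof}

\subsection{Decay of the normal speed}
Apart from $\partial_nf$, every coefficient in \eqref{eq_riccati} is determined by the geometry of $P$. By (A), Proposition \ref{prop_asy}(i), and \eqref{eq_pert} with $\varphi=s$, on $\Gamma_\rho$ we have
\begin{equation}\label{eq_coeff}
\begin{gathered}
\psi=1+O(\rho^{-\alpha}),\qquad k_e=\frac{m-1}\rho+O(\rho^{-1-\alpha}),\\
|X(\psi)|+|k_\nu|\le C\rho^{-1-\alpha},\qquad |H_P|\le C\ell\rho^{-2-\alpha}.
\end{gathered}
\end{equation}

\begin{prop}\label{prop_decay}
Let $F(\rho)\doteq\max_{\Sigma^\rho}|f|$. If $C_1$ is large enough, then $F\le\max\{1,F(\rho_1)\}$ on $[\rho_1,\rho_\infty)$, and
\[
F(\rho)\le C\,(\ell/\rho)^{1+\alpha}\qquad\text{for }\ 3\rho_1\le\rho<\rho_\infty .
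\]
The constant $C$ does not depend on $F(\rho_1)$.
\end{prop}

\begin{proof}
By \eqref{eq_J} and the maximum principle, $F(\rho)=\max_{\Gamma_\rho}|f|$. So $F$ is locally Lipschitz. Let $\rho$ be a point of differentiability with $F(\rho)>0$, and choose $y\in\Gamma_\rho$ with $|f(y)|=F(\rho)$. Then $F'(\rho)=X(|f|)(y)$. Since $y$ maximizes $|f|$ over the whole cap,
\[
\partial_n|f|(y)\ge0 .
\]
This is the only information on the interior that we use. At $y$, Lemma \ref{lem_angle} gives
\[
X(|\beta|)\le-\psi(k_e-|k_\nu|)\,|\sinh\beta|\cosh\beta+\psi|H_P| .
\]
Since $|f|=\psi\sinh|\beta|$, it follows that
\[
F'\le\frac{|X(\psi)|}{\psi}F-\psi(k_e-|k_\nu|)\,F\cosh^2\beta+\psi^2|H_P|\cosh\beta .
\]
For large $C_1$ we have $1/2\le\psi^2\le2$. Then $\cosh^2\beta\ge1+F^2/2$ and $\cosh\beta\le1+2F$. Using \eqref{eq_coeff} and $\ell\le\rho$, we find
\[
F'\le-\frac{m-1-C\rho^{-\alpha}}\rho\Big(F+\frac{F^3}2\Big)+C\ell\rho^{-2-\alpha}.
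\]
Let $\mu\doteq(3+\alpha)/2$, so that $1+\alpha<\mu<2\le m-1$. We fix $C_1$ so large that
\begin{equation}\label{eq_ode}
F'\le-\frac\mu\rho\Big(F+\frac{F^3}2\Big)+C\ell\rho^{-2-\alpha},\qquad C\ell\rho^{-2-\alpha}\le\frac1\rho .
\end{equation}
At a point of differentiability where $F=0$ we have $F'=0$. So \eqref{eq_ode} holds almost everywhere.

The cubic term removes the dependence on the initial value. Where $F\ge1$, \eqref{eq_ode} gives $F'\le-F^3/(2\rho)$, that is,
\[
(F^{-2})'\ge1/\rho .
\]
Hence $F\le\max\{1,F(\rho_1)\}$, and once $F\le1$ it stays so. If $F\ge1$ on $[\rho_1,\rho]$, then $1\ge F(\rho)^{-2}\ge\log(\rho/\rho_1)$, so $\rho<3\rho_1$. We conclude that $F\le1$ for $\rho\ge3\rho_1$.

Dropping the cubic term in \eqref{eq_ode}, we get $(\rho^\mu F)'\le C\ell\rho^{\mu-2-\alpha}$. Integrate from $3\rho_1$. Since $\mu>1+\alpha$ and $\ell\ge1$,
\[
F(\rho)\le(3\rho_1/\rho)^\mu+C\ell\rho^{-1-\alpha}\le C(\ell/\rho)^{1+\alpha}.\qedhere
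\]
\end{proof}

\begin{remark}
In the model \eqref{born}, the charge is $Q=\rho^{m-1}\sinh\beta$. For a flat end and $P=\{t=s\}$, the proof shows that $\rho^{m-1}\max|\sinh\beta|$ does not increase. In this sense (E) prevents the interior from gaining charge as the boundary recedes.
\end{remark}

\subsection{Height estimate}

\begin{cor}\label{cor_height}
There are constants $C_2$ and $C_3\ge3C_1$ such that, with $\rho_2\doteq C_3\ell$,
\[
|u^\rho-v-s|\le C_2\,\ell\,(\ell/r)^\alpha\quad\text{and}\quad|u^\rho|\le\frac{\theta r}{50}\qquad\text{for }\ \rho_2\le r\le\rho<\rho_\infty .
\]
\end{cor}

\begin{proof}
Fix $x$ with $r=|x|\ge3\rho_1$. For $\rho=r$ we have $u^\rho(x)=v(x)+s$. As long as $(u^\rho(x),x)$ stays in $W$, we have $|\partial_\rho u^\rho(x)|=|f|/\omega\le2F(\rho)$. Proposition \ref{prop_decay} then gives
\[
|u^\rho(x)-v(x)-s|\le2\int_r^\rho F\le C_2\,\ell\,(\ell/r)^\alpha .
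\]
Choose $C_3\ge\max\{3C_1,100\,C_2/\theta\}$. For $r\ge\rho_2$ the right-hand side is at most $\theta r/100$, so $|u^\rho(x)|\le\theta r/50$. By continuity in $\rho$, the point never leaves $W$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\Lambda\ge\max\{C_2,2C_3\}$, and take it also larger than the constant of Lemma \ref{lem_complete}. Fix $s\in I$, so that $2\rho_2<R$. Let $S^\pm$ be barriers for $B_R$.

\subsection*{Step 1: Approximating solutions}
Lemma \ref{lem_start} gives a solution of \eqref{Prho} for $\rho=\rho_1$, lying strictly between $S^\pm$. By Lemma \ref{lem_comp}, each problem \eqref{Prho} has at most one solution.

At any solution, the linearized Dirichlet problem is invertible by \eqref{eq_J}. Pull the domains $B_\rho$ back to a fixed one by a smooth family of diffeomorphisms, and apply the implicit function theorem in $C^{2,1/2}$. Together with elliptic regularity, this shows that \eqref{Prho} is solvable for nearby $\rho$, with smooth dependence on $\rho$. We obtain a smooth family $u^\rho$ on a maximal interval $[\rho_1,\rho_\infty)$, and Section \ref{sec_estimates} applies to it.

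\subsection*{Step 2: Confinement}
\emph{For each $\sigma$, the parts of the caps $\Sigma^\rho$ over $B_\sigma$ lie in a compact set independent of $\rho$.}

Let $\Sigma^\rho_{\rm in}$ be the part of $\Sigma^\rho$ over $B_{\min\{\rho,\rho_2\}}$. By the boundary condition and Corollary \ref{cor_height}, $|t|\le\theta r/50$ on $\partial\Sigma^\rho_{\rm in}$. So this boundary lies in $W_R$, strictly between $S^\pm$. By Lemma \ref{lem_graphs}(ii),
\[
\Sigma^\rho_{\rm in}\subseteq D(B_{2\rho_2})\subseteq D(B_R).
\]
Suppose that there is a first value of $\rho$ for which $\Sigma^\rho_{\rm in}$ meets $S^+$. The contact is from the past, and it occurs at an interior point $y\in D(B_R)$. Then $0=H_{\Sigma^\rho}(y)\le H_{S^+}(y)<0$, a contradiction. The same holds for $S^-$.

So $\Sigma^\rho_{\rm in}$ stays in the compact region between $S^\pm$ over $B_{\rho_2}$. Over $\{\rho_2\le r\le\sigma\}$, the claim follows from Corollary \ref{cor_height}.

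\subsection*{Step 3: Continuation}
\emph{We have $\rho_\infty=\infty$.}

Suppose not. By Step 2, all the caps lie in one compact set. By Proposition \ref{prop_decay} and Lemma \ref{lem_angle}, the angle $\beta$ is bounded. So $w$ is bounded on $\Gamma_\rho$, uniformly in $\rho$. Proposition \ref{prop_tilt}(i), with $\tau$ as in (S2), bounds $w$ on $\Sigma^\rho$.

Global elliptic estimates now show that, along a sequence $\rho\to\rho_\infty$, the caps converge smoothly to a solution of \eqref{Prho} with $\rho=\rho_\infty$. By Step 1 the family continues past $\rho_\infty$, a contradiction.

\subsection*{Step 4: Existence of a limit}
Fix $\sigma\ge4\rho_2$. For $\rho\ge4\sigma$, Corollary \ref{cor_height} and Lemma \ref{lem_ext} bound $w$ on $\Sigma^\rho\cap\{r=\sigma\}$. By Step 2 and Proposition \ref{prop_tilt}(i), $w$ is bounded over all of $B_\sigma$, independently of $\rho$.

Interior estimates and a diagonal argument give a sequence $\rho\to\infty$ along which $u^\rho$ converges locally smoothly to a spacelike maximal graph $u_s$ over $S$. The estimate of Corollary \ref{cor_height} passes to the limit, which proves (ii). In particular $u_s=o(r)$. By Lemma \ref{lem_graphs}, the graph $\Sigma_s$ is a Cauchy hypersurface, so it is a maximal slice with asymptotic time $s$. By Proposition \ref{prop_asy}(ii), its induced metric is asymptotically Euclidean, hence complete.

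\subsection*{Step 5: Uniqueness and foliation}
Let $C^{j,1/2}_\gamma$ denote the usual weighted H\"older space of functions of order $O(r^\gamma)$. By \eqref{eq_H}, (A) and Proposition \ref{prop_asy}, the map
\[
\R\times C^{2,1/2}_{-\alpha}(S)\to C^{0,1/2}_{-2-\alpha}(S),\qquad(\sigma,\varphi)\mapsto H(u_s+\sigma+\varphi),
\]
is well defined and smooth near the origin; compare \eqref{eq_pert}. Its derivative with respect to $\varphi$ at the origin is $\varphi\mapsto\J(\omega\varphi)$.

Since $0<\alpha<m-2$ and $V=O(r^{-2-\alpha})$, this operator is Fredholm of index zero \cite[Section 9]{LP}. It is injective by the maximum principle. The implicit function theorem therefore gives a smooth family of maximal graphs $\tilde u_\sigma$, for small $|\sigma|$, with asymptotic time $s+\sigma$ and $\tilde u_0=u_s$.

Let $u$ be any maximal slice with asymptotic time $s$, and let $\sigma>0$ be small. For large $r$ we have $\tilde u_{-\sigma}<u<\tilde u_\sigma$. Lemma \ref{lem_comp}, applied on large balls, gives $\tilde u_{-\sigma}\le u\le\tilde u_\sigma$ on $S$. Letting $\sigma\to0$, we get $u=u_s$. This proves (i).

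By uniqueness, $u_{s+\sigma}=\tilde u_\sigma$. So $u_s$ depends smoothly on $s\in I$. The lapse $\omega\,\partial_su_s$ is annihilated by $\J$ and tends to $1$ at infinity. By the strong maximum principle it takes values in $(0,1]$. Hence $(s,x)\mapsto(u_s(x),x)$ is a diffeomorphism of $I\times S$ onto an open set, which proves (iii). \qed

\section{Proof of Theorems \ref{global} and \ref{cover}}

In this section constants may depend on $\M$.

\begin{lemma}\label{lem_sweep}
Suppose that for each $s\in\R$ there is a maximal slice $u_s$ with asymptotic time $s$. Then $u_s<u_{s'}$ for $s<s'$. Moreover, there are $\kappa\in(0,\theta/2)$ and $r_*\ge r_0$ such that
\[
\sup_s u_s>\kappa r\quad\text{and}\quad\inf_su_s<-\kappa r\qquad\text{for } r\ge r_* .
\]
\end{lemma}

\begin{proof}
The ordering follows from Lemma \ref{lem_comp} and the strong maximum principle. For $a>0$ small, $\rho\ge1/a$ and $c\in[0,a\rho]$, consider on $\{r\ge\rho\}$ the function
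\[
\varphi_c\doteq-1-c+a\rho\big(1-(\rho/r)^\alpha\big).
\]
By \eqref{eq_pert},
\[
H(v+\varphi_c)=a\rho^{1+\alpha}r^{-2-\alpha}\Big(\alpha(m-2-\alpha)+O(a^2+\rho^{-\alpha})\Big).
\]
Fix $a$ so small that, for all large $\rho$, these graphs lie in $W$ and have $H>0$. Take $\rho$ so large that also $u_0>v-1$ on $\{r\ge\rho\}$, and let $s=a\rho$.

The function $u_s-v-\varphi_c$ is positive everywhere when $c=a\rho$. For every $c$, it is positive on $\{r=\rho\}$ and its limit at infinity is at least $1$. It cannot have an interior minimum equal to zero, because $H(u_s)<H(v+\varphi_c)$. Decreasing $c$ to zero, we obtain $u_s>v+\varphi_0$. On $\{r=2\rho\}$ this reads
\[
u_s>v-1+\tfrac a2(1-2^{-\alpha})\,r .
\]
Since $v=o(r)$, the first inequality follows with $\kappa=a(1-2^{-\alpha})/4$. The second is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Assume (b), and apply Theorem \ref{main} with arbitrarily large $R$. By Proposition \ref{prop_asy}(ii), a change of the reference graph $v$ only shifts $s$ by a constant, and every maximal slice has an asymptotic time. So (a) holds, and the maximal slices are the leaves of a smooth foliation. If $\M$ is null geodesically complete, then (b) holds by Lemma \ref{lem_complete}.

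Conversely, assume (a). Replace $\theta$ and $R_0$ by the numbers $\kappa$ and $r_*$ of Lemma \ref{lem_sweep}. Given $R$, the compact set $W_R$ lies strictly between $\Sigma_{-s}$ and $\Sigma_s$ for some $s>0$. On $\Sigma_s$, choose a smooth compactly supported function $\varphi$ with $\J(\omega\varphi)=-1$ over $B_R$. For small $\eps>0$, the graph $S^+$ of $u_s+\eps\varphi$ is a Cauchy hypersurface with $H<0$ over $B_R$. Construct $S^-$ from $\Sigma_{-s}$ in the same way, with the opposite sign. Since $\overline{D(B_R)}\subseteq\pi^{-1}(B_R)$, these are barriers for $B_R$.
\end{proof}

For Theorem \ref{cover}, we show that leaves which do not advance must look, at large scales, as if they had a conical minimum. Too much volume would then lie on normal geodesics issuing from a small area.

\begin{proof}[Proof of Theorem \ref{cover}]
Let $R\ge r_0$ be such that $|\g-\eta|\le1/10$ on $\E_R$. The set $\E_R$ is closed in $\M$. Indeed, on a precompact subset $r$ is bounded as it was for $W$, and $|t|$ is bounded because the Lorentzian distance to and from $S$ is. So we may take $T=\partial_t$ on $\E_R$, and then $\E_R=\pi^{-1}(\{r\ge R\})$.

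A point outside $\Omega$ lies above all the leaves or below all of them. By time reversal, it is enough to show that no point $p\in\E_R$ lies above all the leaves. Suppose that one does. The set $I^+(p)$ contains all points of $\E_R$ with $t\ge2r+\mathrm{const}$, so $u_s\le2r+\mathrm{const}$ for every $s$.

Fix $\delta\in(0,1/10)$. Choose $r_1\ge\max\{R,r_*\}$ such that, for $r\ge r_1$,
\begin{equation}\label{eq_trap}
|\g-\eta|\le\delta^2,\qquad -r/4\le u_0\le u_s\le3r\quad\text{for all } s\ge0 .
\end{equation}
Let $L\doteq r_1/\delta^2$. By Lemma \ref{lem_sweep} and compactness, there is $s>0$ such that
\begin{equation}\label{eq_cone}
u_s\ge\kappa r\qquad\text{for } r_1\le r\le14L .
\end{equation}
By \eqref{eq_trap}, the set
\[
\mathcal K\doteq\{L\le t\le2L,\ \delta L\le r\le2\delta L\}
\]
lies in $I^+(\Sigma_s)$. Below, constants $C$ are independent of $\delta$.

\smallskip
\emph{Location of the foot points.} Let $y\in\mathcal K$. Since $\Sigma_s$ is Cauchy, there is a geodesic $\gamma$ from a point $z\in\Sigma_s$ to $y$ that realizes the distance from $\Sigma_s$. We claim that
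\begin{equation}\label{eq_foot}
\pi(z)\in B_\rho,\qquad\rho\doteq72\,\delta^2L/\kappa .
\end{equation}
As $\rho\ge r_1$, we may assume $r(z)>r_1$. Let $y'$ be the first point of $\gamma$ with $r=r_1$, and let $y'=y$ if there is no such point. Every point of $\{r=r_1,\ t>3L\}$ lies in $I^+(y)$, so $t(y')\le3L$ by causality. Between $z$ and $y'$ we have $|dx|\le2\,dt$. Hence, by \eqref{eq_trap},
\[
r(z)\le L+2\big(3L+r(z)/4\big).
\]
So $r(z)\le14L$, and $t(z)\ge\kappa r(z)$ by \eqref{eq_cone}. By the first inequality in \eqref{eq_trap}, the length of $\gamma$ up to $y'$ is at most
\[
t(y')-t(z)+3\delta^2L .
\]

Let $z_0$ be the point of $\Sigma_s\cap\{r=r_1\}$ in the same radial direction as $y'$, so that $0\le t(z_0)\le3r_1$. The straight segment from $z_0$ to $y'$ is either vertical or has speed at most $4\delta$. Its length is therefore at least
\[
\sqrt{1-33\delta^2}\,\big(t(y')-t(z_0)\big)\ge t(y')-3r_1-66\,\delta^2L
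\]
in the second case, and at least $t(y')-3r_1-3\delta^2L$ in the first. The initial part of $\gamma$ maximizes the distance from $\Sigma_s$ to $y'$. Comparing the lengths, we get $t(z)\le72\,\delta^2L$, and \eqref{eq_foot} follows.

\smallskip
\emph{Area of the set of foot points.} Let $A$ be the part of $\Sigma_s$ over $B_\rho$. The leaves are maximal Cauchy hypersurfaces. So their orthogonal trajectories define an area-preserving map from $\Sigma_s$ to $\Sigma_0$, which sends $A$ into $\Sigma_0\cap J^-(A)$.

Let $z'\in\Sigma_0\cap J^-(A)$ with $r(z')>\rho$. A causal curve from $z'$ to $A$ stays in $J^-(\Sigma_s)$, so it first reaches $\{r=\rho\}$ at a time $t\le3\rho$. Hence $r(z')-\rho\le2(3\rho+r(z')/4)$, that is, $r(z')\le14\rho$. Since $\Sigma_0$ is asymptotically Euclidean,
\begin{equation}\label{eq_area}
|A|\le C\rho^m\le C\delta^{2m}L^m .
\end{equation}

\smallskip
\emph{Time spent in $\mathcal K$.} We claim that along a future timelike curve, $t$ is strictly increasing on the set of points lying in $\mathcal K$. This is clear for arcs that stay in $\E_{r_1}$. Consider any other arc between two points of $\mathcal K$, and let $t'$ and $t''$ be the times of its first and last points on $\{r=r_1\}$. One can travel along that cylinder at speed $1/2$, so causality forces $t''\ge t'-2\pi r_1$. The two outer portions of the arc together increase $t$ by at least $\delta L-r_1>2\pi r_1$. This proves the claim. Consequently, a timelike curve spends proper time at most $2L$ in $\mathcal K$.

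\smallskip
\emph{Conclusion.} By (E), $H=0$ and the Raychaudhuri equation, the normal exponential map of $\Sigma_s$ has Jacobian at most $1$ up to the first focal point; see \cite{TG}. By \eqref{eq_foot}, $\mathcal K$ is covered by maximizing normal geodesics issuing from $A$. The area formula and \eqref{eq_area} give
\[
C^{-1}\delta^mL^{m+1}\le\operatorname{Vol}(\mathcal K)\le2L\,|A|\le C\delta^{2m}L^{m+1}.
\]
This is false for small $\delta$.
\end{proof}

\appendix

\section{Application to the Einstein equations}\label{app_einstein}

When the wedge can be opened up to the light cone, every asymptotic inertial frame has its own maximal foliation.

\begin{theorem}\label{thm_boost}
Let $\M$ be globally hyperbolic, of dimension $m+1\ge4$, and let \textup{(E)} hold. Suppose that one system of coordinates satisfies \textup{(A)} for every $\theta<1$, with $R_0$ and $c_j$ depending on $\theta$.
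\begin{itemize}
\item[(i)] If $\M$ has no maximal slice, then for each $R>\Lambda R_0$ one of the null geodesics leaving $\partial B_R$ inwards, as in Lemma \ref{lem_complete}, is incomplete and has affine length at most $2R$.
\item[(ii)] If $\M$ is null geodesically complete, then for each $a\in\R^m$ with $|a|<1$, the maximal Cauchy hypersurfaces given outside a compact set by $t=a\cdot x+o(r)$ are the leaves of a smooth foliation parametrized by $\R$.
\end{itemize}
\end{theorem}

\begin{proof}
Item (i) follows from Theorem \ref{main} and Lemma \ref{lem_complete}, and needs only one value of $\theta$.

For (ii), take $\theta>|a|$. Let $\chi(r)$ take values in $[0,1]$, vanish on a large ball, equal $1$ near infinity, and have $|r\chi'|$ small. Replace the end of $S$ by the graph of $\chi(r)\,a\cdot x$. The result is a spacelike hypersurface $S'$. It is Cauchy by the proof of Lemma \ref{lem_graphs}(i), carried out in a wedge of slope between $|a|$ and $\theta$, where causal curves satisfy $|dx|\le(1+o(1))|dt|$.

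A Lorentz transformation of the coordinates maps $\{t=a\cdot x\}$ to $\{t'=0\}$. In the new coordinates, $S'$ satisfies (A) on a sufficiently thin wedge. Theorem \ref{global} now applies.
\end{proof}

Consider smooth vacuum initial data $(S,h,K)$ in dimension $m=3$, where $S$ is the union of a compact set and one end. Assume that on the end
\[
\partial^j(h-\delta)=O(r^{-\alpha'-j}),\qquad\partial^jK=O(r^{-1-\alpha'-j})
\]
for some $\alpha'>0$ and all $j$. The boost theorem of Christodoulou \& \'O Murchadha \cite{CO} holds in weighted Sobolev spaces of any sufficiently high order. It shows that the maximal globally hyperbolic development satisfies (A) for every $\theta<1$, with some $\alpha>0$. Hypothesis (E) holds because $\Ric=0$. So Theorems \ref{main}, \ref{global} and \ref{thm_boost} apply to all such developments, with no smallness or symmetry assumption on the data.

\section{Proof of Proposition \ref{prop_asy}}\label{app_asy}

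For $\gamma\in(-1,1)\setminus\{0\}$, the operator
\[
\Delta:C^{2,1/2}_\gamma(\{r\ge\rho\})\to C^{0,1/2}_{\gamma-2}(\{r\ge\rho\})
\]
has a bounded right inverse $G$. To construct it, extend the function to $\R^m$ and integrate against the Newtonian kernel, subtracting the value of the kernel at $x=0$ when $\gamma>0$. By scaling, the norm of $G$ can be taken independent of $\rho$.

\begin{proof}[Proof of \textup{(i)}]
Write
\[
H(v)=\Delta v+H(0)+\mathcal R(v),\qquad\mathcal R(0)=0 .
\]
By \eqref{eq_H} and (A), $H(0)$ is bounded in $C^{0,1/2}_{-1-\alpha}$. Consider the ball of radius $A\doteq2\|G\|\,\|H(0)\|+1$ in $C^{2,1/2}_{1-\alpha}(\{r\ge\rho\})$. For $v$ in this ball, $|v|/r$ and $|Dv|$ are $O(r^{-\alpha})$. The derivative of $\mathcal R$ at $v$ is then a linear operator of the form
\begin{equation}\label{eq_small}
O(r^{-\alpha})D^2+O(r^{-1-\alpha})D+O(r^{-2-\alpha}).
\end{equation}
The corresponding weighted H\"older bounds on its coefficients involve only $c_0,\dots,c_3$. So $\mathcal R$ maps the ball into $C^{0,1/2}_{-1-\alpha}$ with Lipschitz constant at most $C\rho^{-\alpha}$.

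For $\rho\ge C$, the map $v\mapsto-G(H(0)+\mathcal R(v))$ is therefore a contraction of the ball. Its fixed point solves $H(v)=0$. The bounds on higher derivatives follow from Schauder estimates on rescaled annuli.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Here constants may depend on $u$. By Lemma \ref{lem_ext}, $D^ju=O(r^{1-j})$. Since $u=o(r)$, interpolation gives $Du\to0$ and $rD^2u\to0$. Differentiating the equation \eqref{eq_H}, we find that each derivative $u_k$ satisfies
\[
(\delta^{ij}+o(1))\,\partial_{ij}u_k+o(r^{-1})\cdot Du_k=O(r^{-2-\alpha}).
\]
Applied to $r^{-\alpha}$, the operator on the left gives $-(\alpha(m-2-\alpha)+o(1))r^{-2-\alpha}$. As $u_k\to0$, the maximum principle yields $Du=O(r^{-\alpha})$. So $u=O(r^{1-\alpha})$.

The difference $\varphi=u-v$ solves a homogeneous linear elliptic equation, whose coefficients are bounded with all their derivatives on rescaled annuli. By Schauder estimates, a bound $\varphi=O(r^\gamma)$ implies $D^j\varphi=O(r^{\gamma-j})$. Taking $\gamma=1-\alpha$, we see that the operator in this equation differs from $\Delta$ by one of the form \eqref{eq_small}.

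Suppose now that $\varphi=O(r^\gamma)$ with $0\le\gamma<1$. Then $\Delta\varphi\in C^{0,1/2}_{\gamma'-2}$ for any nonzero $\gamma'\in[\gamma-\alpha,\gamma-\alpha/2]$. The function $\varphi-G\Delta\varphi$ is harmonic near infinity and is $o(r)$, so it equals a constant plus $O(r^{2-m})$. Hence
\[
\varphi=\mathrm{const}+O(r^{\gamma'}).
\]
After finitely many such steps, $\varphi$ is bounded. One more step, with $\gamma=0$ and $\gamma'=-\alpha$, gives $\varphi=s+O(r^{-\alpha})$. The estimates on the derivatives follow from Schauder estimates for $\varphi-s$.
\end{proof}

\end{document}
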